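\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,times}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\OPTLP}{\mathrm{OPT}_{\mathrm{LP}}}
\newcommand{\core}{\mathrm{core}}
\newcommand{\pos}{\mathrm{pos}}
\newcommand{\vol}{\mathrm{vol}}

\title{Beating $1-1/e$ for Generalized Assignment in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the $d$-dimensional \emph{generalized assignment problem} ($d$-GAP), items are packed into bins, each with $d$ capacity constraints, so as to maximize profit. Sizes and profits may depend on the bin. Independent rounding of the configuration LP has approximation factor $1-1/e-\eps$ for every constant $d$. We determine when this factor can be beaten.
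\begin{enumerate}
\item For \emph{every} constant $d$, we give a randomized polynomial-time algorithm with approximation factor $1-1/e+\Omega(1/d^2)$. To our knowledge, no factor above $1-1/e$ was known for any $d\ge2$, and none was known for $d\ge3$ even with identical bins (\emph{vector multiple knapsack}). The algorithm adapts an idea of Bhore, Chan, and Manurangsi from geometric maximum coverage: start from a conflict-free partial solution, and then complete it.
\item For the classical case $d=1$, we give a $0.646$-approximation algorithm. The best previous factor we know of is due to Feige and Vondr\'ak [FOCS'06], and exceeds $1-1/e\approx0.632$ by about $10^{-180}$.
\item The advantage over $1-1/e$ has to vanish as $d$ grows: for every $\eps>0$, there is a constant $d$ for which factor $1-1/e+\eps$ is NP-hard, even with identical bins and unit profits.
\end{enumerate}
\end{abstract}

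\section{Introduction}

The \emph{generalized assignment problem} (GAP) is a standard model for allocating indivisible items under capacity constraints. We are given bins of capacity~1 and a set of items. Placing item $j$ in bin $i$ uses capacity $s_{ij}$ and earns profit $p_{ij}$. Each item can be placed at most once, and the goal is to maximize the total profit. If a bin has several resources, such as processors and memory, then $s_{ij}$ is a vector in $\R^d$, and we call the problem \emph{$d$-GAP}. When sizes and profits do not depend on the bin, we obtain the (uniform) \emph{$d$-dimensional vector multiple knapsack} problem.

These problems are relatives of maximum coverage: each bin selects a set of items that fits, and an item selected twice pays only once. They inherit the approximation factor $1-1/e$, which is optimal for maximum coverage unless $\mathrm{P}=\mathrm{NP}$~\cite{Feige}. The sets available to a bin are far from arbitrary, however. This raises the following question:

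\begin{quote}
\emph{For which $d$ do capacity constraints provide enough structure to beat $1-1/e$? And can the improvement be more than negligible when $d=1$?}
\end{quote}

\paragraph{Prior work in one dimension.}
The main results are as follows.
\begin{itemize}
\item \emph{Rounding by matching}: Shmoys and Tardos~\cite{ST} rounded the natural LP by dividing each bin into slots and matching items to slots. Chekuri and Khanna~\cite{CK} observed that this gives factor $1/2$. They also gave a PTAS for the case when sizes and profits do not depend on the bin.
\item \emph{Independent rounding}: Fleischer, Goemans, Mirrokni, and Sviridenko~\cite{FGMS} obtained factor $1-1/e-\eps$ by letting each bin independently sample a set from a solution to the configuration LP.
\item \emph{Beyond $1-1/e$}: Feige and Vondr\'ak~\cite{FV} studied the LP solutions on which independent rounding is nearly tight, and obtained factor $1-1/e+\eps_0$ for an absolute constant $\eps_0>0$. The value usually quoted for $\eps_0$ is $10^{-180}$.
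\item \emph{Hardness}: Chakrabarty and Goel~\cite{CG} proved that factor $10/11+\eps$ is NP-hard.
\end{itemize}

\paragraph{Prior work in higher dimensions.}
The algorithm of Fleischer et al.\ only needs an approximation scheme for a single bin, so it gives $1-1/e-\eps$ for every constant $d$. For $d=2$ and identical bins, Cohen, Kulik, and Shachnai~\cite{CKS} improved this to $1-\frac{\ln2}{2}-\eps\approx0.653$. We know of no improvement for identical bins with $d\ge3$, or for general bins with $d\ge2$.

\begin{table}[h]\centering\small
\begin{tabular}{lll}
problem & previous factor & new factor\\\noalign{\smallskip}\hline\noalign{\smallskip}
GAP ($d=1$) & $1-1/e+10^{-180}$ \cite{FV} & {\boldmath$0.646$} (Sec.~\ref{sec:one})\\
identical bins, $d=2$ & $0.653$ \cite{CKS} & (not improved)\\
identical bins, $d\ge3$ & $1-1/e-\eps$ \cite{FGMS} & {\boldmath$1-1/e+\Omega(1/d^2)$} (Sec.~\ref{sec:all})\\
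$d$-GAP, $d\ge2$ & $1-1/e-\eps$ \cite{FGMS} & {\boldmath$1-1/e+\Omega(1/d^2)$} (Sec.~\ref{sec:all})\\\noalign{\smallskip}\hline
\end{tabular}
\caption{Approximation factors of polynomial-time algorithms for constant $d$.}
\end{table}

\paragraph{Main new result.}
We show that $1-1/e$ can be beaten for $d$-GAP for every constant $d$ (Theorem~\ref{thm:all}). Our starting point is the recent algorithm of Bhore, Chan, and Manurangsi~\cite[Section~3]{BCM} for geometric maximum coverage. They argue that if neither LP rounding nor greedy beats $1-1/e$, then the LP solution is very regular. In that case they extract a large subfamily of essentially disjoint sets and pre-load greedy with it. The head start survives to the end.

Two obstacles arise for $d$-GAP. First, a set that fits in a bin can be arbitrarily large, so sampling does not give many disjoint sets. We only ask for disjointness of a \emph{core} of $O(d)$ profitable items in each set, and show that simpler algorithms win unless the cores carry a constant share of the profit. Second, we must choose one set \emph{per bin}. Under this constraint greedy only has factor $1/2$, and pre-loading uses up particular bins. We therefore pre-load at random, preserving the LP marginals exactly, and finish by independent rounding. The gain then appears in the second-order term of an expansion.

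\paragraph{More new results, on one dimension.}
For $d=1$ we obtain factor $0.646$ (Theorem~\ref{thm:one}). The plan is again to return the better of LP rounding and a solution built on a conflict-free packing, but now the packing is found exactly, by bipartite matching. The main ingredient is a \emph{splitting lemma} for knapsack solutions. Given $L$ feasible sets, it uses two additional bins to replace one copy of every item by two half-copies in different bins, in a form that a matching can round without loss.

\paragraph{Hardness.}
Section~\ref{sec:hard} shows that no factor $1-1/e+\eps$ works for all constant $d$ unless $\mathrm{P}=\mathrm{NP}$. We do not determine the optimal factor for any particular $d$. For $d=1$ it now lies between $0.646$ and $10/11$.

\section{Preliminaries}

\begin{definition}
An instance of \emph{$d$-GAP} consists of bins $i$, items $j$, sizes $s_{ij}\in\R_{\ge0}^d$, and profits $p_{ij}\ge0$. A set $S$ of items \emph{fits} in bin $i$ if every coordinate of $\sum_{j\in S}s_{ij}$ is at most~$1$. We then call $(i,S)$ a \emph{configuration}, and write $p_i(S)=\sum_{j\in S}p_{ij}$. We want pairwise disjoint sets $S_i$, with $S_i$ fitting in bin $i$, that maximize $\sum_ip_i(S_i)$.

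The \emph{configuration LP} has a variable $x_{i,S}\ge0$ for each configuration:
\[\begin{array}{lll}
\text{max} & \displaystyle\sum_{i,S}p_i(S)\,x_{i,S}\\
\text{s.t.} & \displaystyle\sum_Sx_{i,S}=1 & \forall i\\
 & \displaystyle\sum_iy_{ij}\le1,\quad\text{where }y_{ij}:=\sum_{S\ni j}x_{i,S} & \forall j.
\end{array}\]
\end{definition}

The optimal LP value $\OPTLP$ is an upper bound on the optimal profit. The LP algorithm of Fleischer et al., combined with Frieze and Clarke's PTAS for $d$-dimensional knapsack, gives the following.

\begin{fact}[\cite{FGMS,FC}]\label{fact:lp}
For any constants $d$ and $\eps>0$, a feasible solution $x$ to the configuration LP with polynomial-size support and value at least $(1-\eps)\OPTLP$ can be found in polynomial time.
\end{fact}

We fix such a solution $x$, denote its value by $\LP$, and only consider configurations in its support.

\paragraph{The coverage view.}
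A \emph{point} is a pair $(j,t)$, where $j$ is an item and $t>0$ is real. A configuration $(i,S)$ \emph{covers} $(j,t)$ if $j\in S$ and $p_{ij}\ge t$. For a function $f$ on points, write $\int f=\sum_j\int_0^\infty f(j,t)\,dt$. Suppose that every bin selects a configuration, and every selected item goes to the most profitable bin that selected it. The result is feasible, and its profit is exactly the measure of the covered points.

Whenever a point $(j,t)$ is fixed, we write
\[ y_i=\begin{cases}y_{ij}&\text{if }p_{ij}\ge t,\\0&\text{otherwise,}\end{cases}\qquad\qquad Y=\sum_iy_i\le1.\]
Note that $\int Y=\LP$.

In \emph{independent rounding}, each bin $i$ independently selects $S$ with probability $x_{i,S}$. A point is missed with probability
\begin{equation}\label{eq:Q}
Q:=\prod_i(1-y_i)\ \le\ \exp\Big(-Y-\frac12\sum_iy_i^2\Big).
\end{equation}
We will also use the inequality
\begin{equation}\label{eq:conc}
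1-e^{-Y}\ \ge\ (1-1/e)\,Y+\frac{Y(1-Y)}{2e}\qquad\text{for }Y\in[0,1].
\end{equation}
It holds because the left side minus the right side is concave on $[0,1]$ and vanishes at both ends.

\section{LP-Based Approximation Algorithm in Any Constant Dimension}\label{sec:all}

\begin{theorem}\label{thm:all}
For every constant $d$, there is a randomized polynomial-time algorithm for $d$-GAP with expected profit at least $(1-1/e+\Omega(1/d^2))\,\OPTLP$.
\end{theorem}

\begin{proof}
Let $N=4000d$ and $\delta=10^{-4}/N$. We will obtain expected profit at least $(1-1/e+10^{-3}\delta^2)\LP$. The theorem follows by taking $\eps=10^{-4}\delta^2$ in Fact~\ref{fact:lp}.

Let $V_i=\sum_Sp_i(S)x_{i,S}$, so that $\sum_iV_i=\LP$. Call a pair $(i,j)$ \emph{popular} if $y_{ij}>\delta$, and \emph{light} if $p_{ij}\le V_i/(40d)$. Call a configuration $(i,S)$ \emph{rich} if $p_i(S)>100V_i$. The \emph{core} of a rich configuration is empty. For any other configuration, let
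\[ \core(i,S)=\{j\in S:\ (i,j)\text{ is neither popular nor light}\}.\]
Every core has fewer than $100\cdot40d=N$ items.

Two configurations \emph{conflict} if they belong to the same bin or their cores intersect. Let $\Gamma(\pi)$ be the set of configurations that conflict with $\pi$, including $\pi$ itself. The LP constraints imply
\[ x(\Gamma(\pi)):=\sum_{\pi'\in\Gamma(\pi)}x_{\pi'}\ \le\ 1+|\core(\pi)|\ \le\ N.\]

\paragraph{Algorithm.} Return the best of the following four solutions.
\begin{enumerate}
\item Apply {\bf independent rounding} to $x$.
\item Apply {\bf boosted rounding}: bin $i$ independently selects $S$ with probability $2x_{i,S}/1.01$ if $(i,S)$ is rich, and with probability $x_{i,S}/1.01$ otherwise. With the remaining probability it stays empty.
\item Apply {\bf iterative rounding} to the light pairs, as described below.
\item Apply {\bf pre-loaded rounding}:
\begin{enumerate}
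\item For each configuration $\pi$, independently draw a Poisson variable $P_\pi$ with mean $\delta x_\pi$, and a coin that shows heads with probability $e^{-\delta(N-x(\Gamma(\pi)))}$.
\item \emph{Accept} $\pi$ if its coin shows heads, $P_\pi=1$, and $P_{\pi'}=0$ for all $\pi'\in\Gamma(\pi)\setminus\{\pi\}$.
\item A bin with an accepted configuration selects it (there is at most one). Every other bin $i$ independently selects $S$ with probability $x_{i,S}$.
\end{enumerate}
\end{enumerate}

\paragraph{Intuition.}
Lines 1--3 dispose of LP solutions whose profit comes mostly from outside the cores. Line~4 finds an independent set in the conflict graph by sampling and deleting, as in \cite{CH,BCM}. The coins make acceptance probabilities exactly proportional to $x$, a standard device known as attenuation. Thus each bin on its own behaves as in independent rounding. Two bins, however, can never be pre-loaded with the same core item, so they collide slightly less often. Conflicts also create unwanted correlations. These are of lower order, because cores are small and contain no popular pairs.

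\paragraph{The four cases.}
Give each triple $(i,S,j)$ with $j\in S$ the weight $p_{ij}x_{i,S}$. The total weight is $\LP$. For every triple, either $(i,j)$ is popular, or $(i,S)$ is rich, or $(i,j)$ is light, or $j\in\core(i,S)$. So at least one of the following holds:
\begin{enumerate}
\item[(1)] the popular triples have weight at least $0.1\,\LP$;
\item[(2)] the rich triples have weight at least $0.1\,\LP$;
\item[(3)] the light triples have weight at least $0.7\,\LP$;
\item[(4)] the core triples have weight at least $0.1\,\LP$.
\end{enumerate}
We analyze each line of the algorithm in the corresponding case.

\paragraph{Analysis of independent rounding (line 1).}
Fix a point and let $\sigma=\sum_iy_i^2\le1$. By (\ref{eq:Q}) and (\ref{eq:conc}), the point is covered with probability at least
\[ (1-e^{-Y})+e^{-Y}(1-e^{-\sigma/2})\ \ge\ (1-1/e)Y+\frac{\sigma}{3e}.\]
In case (1), $\int\sigma=\sum_{i,j}p_{ij}y_{ij}^2\ge0.1\,\delta\,\LP$. So the expected profit is at least $(1-1/e+\delta/100)\LP$.

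\paragraph{Analysis of boosted rounding (line 2).}
By Markov's inequality, the rich configurations of a bin have total $x$-value at most $0.01$. Hence the probabilities in line~2 sum to at most~1. Fix a point, and let $R\le Y$ be the total $x$-value of the rich configurations covering it. It is covered with probability at least
\[ 1-e^{-(Y+R)/1.01}\ \ge\ \frac{(1-e^{-Y})+e^{-Y}(1-e^{-R})}{1.01}\ \ge\ \frac{(1-1/e)(Y+R/e)}{1.01}.\]
In case (2), $\int R\ge0.1\,\LP$. So the expected profit is at least $0.648\,\LP$.

\paragraph{Analysis of iterative rounding (line 3).}
This step is a standard counting argument (see \cite{LRS}). Introduce a variable $w_{ij}\ge0$ for each light pair. Maximize $\sum p_{ij}w_{ij}$ subject to $\sum_iw_{ij}\le1$ for each item and the $d$ capacity constraints of each bin. The choice $w_{ij}=y_{ij}$ is feasible, so in case (3) the optimum is at least $0.7\,\LP$.

While variables remain, compute an optimal vertex. If some $w_{ij}=0$, delete that variable. If some $w_{ij}=1$, place $j$ in bin $i$, reduce the capacities of $i$, and delete all variables of $j$. Otherwise, all $n'$ remaining variables lie in $(0,1)$. Each tight item constraint then involves at least two variables, so there are at most $n'/2$ such constraints. A vertex has $n'$ linearly independent tight constraints, so at least $n'/(2d)$ bins still have variables. One of these bins, say $i$, has at most $2d$ variables, and we delete them all.

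This last operation lowers the LP value by at most $2d\cdot V_i/(40d)=V_i/20$, and it happens at most once per bin. The other operations lose nothing. The final profit is at least $0.65\,\LP$.

\paragraph{Analysis of the independent set (lines 4(a) and 4(b)).}
Let $A_\pi$ be the indicator that $\pi$ is accepted. Then
\begin{equation}\label{eq:one}
\Ex[A_\pi]\ =\ \delta x_\pi e^{-\delta x(\Gamma(\pi))}\cdot e^{-\delta(N-x(\Gamma(\pi)))}\ =\ \delta e^{-\delta N}x_\pi.
\end{equation}
If distinct configurations $\pi,\pi'$ conflict, then $A_\pi A_{\pi'}=0$. If they do not, the same calculation gives
\begin{equation}\label{eq:two}
\Ex[A_\pi A_{\pi'}]\ =\ \delta^2x_\pi x_{\pi'}\,e^{-\delta(2N-x(\Gamma(\pi)\cap\Gamma(\pi')))}\ \in\ \big[(1-2\delta N)\,\delta^2x_\pi x_{\pi'},\ \ \delta^2x_\pi x_{\pi'}\big].
\end{equation}
Finally, acceptance of $\pi$ requires $P_\pi=1$. So for distinct $\pi_1,\ldots,\pi_k$,
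\begin{equation}\label{eq:many}
\Ex[A_{\pi_1}\cdots A_{\pi_k}]\ \le\ \delta^kx_{\pi_1}\cdots x_{\pi_k}.
\end{equation}

\paragraph{Analysis of the completion (line 4(c)).}
Fix a point $(j,t)$ with $Y>0$. Let $\chi_\pi$ indicate that $\pi$ covers it. Let $m_i$ be the total $x$-value of the configurations of bin $i$ that cover the point and have $j$ in their core, and let $M=\sum_im_i$. Then $m_i\le\min\{y_i,\delta\}$, and $\int M$ is the weight of the core triples. Define
\[ \Delta_i=\sum_SA_{i,S}\,(\chi_{i,S}-y_i).\]
Conditioned on the accepted configurations, the bins are independent, and bin $i$ misses the point with probability $1-y_i-\Delta_i$. Expanding over all subsets $T$ of bins,
\begin{equation}\label{eq:expand}
\Pr[\text{the point is missed}]\ =\ \sum_T(-1)^{|T|}\ \Ex\Big[\prod_{i\in T}\Delta_i\Big]\prod_{i\notin T}(1-y_i).
\end{equation}
We bound the terms according to $|T|$, using
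\begin{equation}\label{eq:center}
\sum_Sx_{i,S}(\chi_{i,S}-y_i)=0\qquad\text{and}\qquad\sum_Sx_{i,S}\,|\chi_{i,S}-y_i|\le2y_i.
\end{equation}
The term $T=\emptyset$ equals $Q$. The terms with $|T|=1$ vanish, by (\ref{eq:one}) and (\ref{eq:center}). By (\ref{eq:many}) and (\ref{eq:center}), the terms with $|T|\ge3$ contribute at most $\sum_{k\ge3}(2\delta Y)^k/k!\le2\delta^3Y$.

Now let $T=\{i,i'\}$. Draw configurations $\pi$ of $i$ and $\pi'$ of $i'$ independently according to $x$, and let $\kappa$ indicate that they conflict. By (\ref{eq:two}) and (\ref{eq:center}),
\begin{align*}
\Ex[\Delta_i\Delta_{i'}]/\delta^2
&\le\ \Ex[(1-\kappa)(\chi_\pi-y_i)(\chi_{\pi'}-y_{i'})]+2\delta N\cdot4y_iy_{i'}\\
&=\ -\Ex[\kappa\,(\chi_\pi-y_i)(\chi_{\pi'}-y_{i'})]+8\delta Ny_iy_{i'}\\
&\le\ -\Ex[\kappa\chi_\pi\chi_{\pi'}]+y_{i'}\Ex[\kappa\chi_\pi]+y_i\Ex[\kappa\chi_{\pi'}]+8\delta Ny_iy_{i'}.
\end{align*}
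Two configurations with $j$ in their cores conflict, so $\Ex[\kappa\chi_\pi\chi_{\pi'}]\ge m_im_{i'}$. For fixed $\pi$, each of its fewer than $N$ core items lies in $\core(\pi')$ with probability at most $\delta$. Hence $\Ex[\kappa\chi_\pi]\le\delta Ny_i$, and symmetrically $\Ex[\kappa\chi_{\pi'}]\le\delta Ny_{i'}$. Since $10\delta N=10^{-3}$, we obtain
\[ \Ex[\Delta_i\Delta_{i'}]\ \le\ \delta^2\big({-m_im_{i'}}+10^{-3}y_iy_{i'}\big).\]

The product multiplying this term in (\ref{eq:expand}) lies in $[Q,1]$. Let $W=\sum_{i<i'}m_im_{i'}$, and note that $(M^2-\delta Y)/2\le W\le1/2$ and $\sum_{i<i'}y_iy_{i'}\le Y/2$. Collecting all terms,
\begin{align*}
\Pr[\text{the point is missed}]
&\le\ Q\,(1-\delta^2W)+(5\cdot10^{-4}+2\delta)\,\delta^2Y\\
&\le\ e^{-Y}-\delta^2W/e+(5\cdot10^{-4}+2\delta)\,\delta^2Y\\
&\le\ e^{-Y}-\frac{\delta^2M^2}{2e}+6\cdot10^{-4}\,\delta^2Y.
\end{align*}
By (\ref{eq:conc}), the point is covered with probability at least
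\[ (1-1/e)Y+\delta^2\left(\frac{Y(1-Y)+M^2}{2e}-6\cdot10^{-4}\,Y\right).\]
Since $M\le Y\le1$, we have $Y(1-Y)+M^2\ge M^2/Y\ge M/5-Y/100$. In case (4), the last expression has integral at least $\LP/100$. As $\frac1{200e}-6\cdot10^{-4}>10^{-3}$, the expected profit is at least $(1-1/e+10^{-3}\delta^2)\LP$.
\end{proof}

\section{A 0.646-Approximation Algorithm in One Dimension}\label{sec:one}

When $d=1$, the space reserved for an item can hold any smaller item. This lets a bin postpone some of its decisions, and a bipartite matching can then make these decisions for all bins at once. Matching items to slots goes back to Shmoys and Tardos~\cite{ST}, and moving an item into the space of the next larger one is the idea behind linear grouping~\cite{FL}.

\subsection{The Splitting Lemma}

In this subsection we consider a single bin, with item sizes $s_j$.

\begin{definition}
A \emph{rigid slot} contains one item and supplies $1$ unit to it. A \emph{shared slot} contains one or two items and supplies $1/2$ to each. The \emph{size} of a slot is the size of its largest item. A \emph{plan} is a collection of slots of total size at most~$1$. The \emph{supply} of an item in a plan is the total amount supplied to it by these slots.
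\end{definition}

Choosing at most one item from each slot of a plan always gives a set that fits.

\begin{lemma}[Splitting lemma]\label{lem:split}
Let $S_1,\ldots,S_L$ be sets that fit in the bin, not necessarily distinct. Number the items of their union $1,\ldots,n$ so that $s_1\ge\cdots\ge s_n$, and let $r_j=|\{\ell:j\in S_\ell\}|$. In polynomial time we can find plans $\Pi_0,\ldots,\Pi_L$ such that every item $j$ has
\begin{itemize}
\item supply $1$ in exactly $r_j-1$ plans,
\item supply $1/2$ in exactly two plans if $j\ge2$, and in exactly one plan if $j=1$,
\item supply $0$ in all other plans.
\end{itemize}
\end{lemma}

\begin{proof}
Call the indices $1,\ldots,L$ \emph{rows}. For each item $j$, we choose a row $\ell_j$ with $j\in S_{\ell_j}$ and a bit $b_j$. Let $\ell_1$ be any row containing item~1, and let $b_1=0$. For $j=2,\ldots,n$:
\begin{itemize}
\item If $j\in S_{\ell_{j-1}}$, call $j$ \emph{blocked}, and set $\ell_j=\ell_{j-1}$ and $b_j=1-b_{j-1}$.
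\item Otherwise, let $\ell_j$ be any row containing $j$, and set $b_j=b_{j-1}$.
\end{itemize}
For each item $j$ and each row $\ell$ containing it, create a slot with \emph{home} $\ell$. If $\ell=\ell_j$, this is the shared slot $e_j=\{j,j+1\}$ (where $e_n=\{n\}$). Otherwise, it is a rigid slot $\{j\}$. In either case its size is $s_j$, so the slots with a given home have total size at most~1. Item $j$ lies in $r_j-1$ rigid slots, in $e_j$, and in $e_{j-1}$ if $j\ge2$. It remains to distribute the slots among the plans so that no plan has two slots with a common item.

\paragraph{Moving slots.}
Consider any ordering of the rows, and let $\pos(\ell)\in\{1,\ldots,L\}$ be the position of row $\ell$. A slot with home $\ell$ either \emph{stays} and goes to $\Pi_{\pos(\ell)}$, or \emph{moves} and goes to $\Pi_{\pos(\ell)-1}$. The rules are:
\begin{enumerate}
\item[(i)] The slot $e_j$ moves iff $b_j=1$.
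\item[(ii)] If $j$ is not blocked, its rigid slots move iff $b_j=1$.
\item[(iii)] If $j$ is blocked, its rigid slot with home $\ell$ moves iff $\pos(\ell)<\pos(\ell_j)$.
\end{enumerate}
If $j$ is not blocked, the slots containing $j$ have distinct homes, and either all of them move or all of them stay. So they go to distinct plans. If $j$ is blocked, let $k=\pos(\ell_j)$. The slots $e_{j-1}$ and $e_j$ have the same home and opposite bits, so one goes to $\Pi_{k-1}$ and the other to $\Pi_k$. The rigid slots of $j$ go to distinct plans with index less than $k-1$ or greater than $k$. Thus the supplies are as claimed, for every ordering.

\paragraph{Ordering the rows.}
For a row $\ell$ and a set $B$ of other rows, let $\vol(\ell,B)$ be the total size of the slots with home $\ell$ that move when $B$ is the set of rows preceding $\ell$. Rules (i) and (ii) do not depend on the ordering, and the condition in rule (iii) says that $\ell_j\notin B$. So $\vol(\ell,B)$ is well defined, and it does not increase when $B$ grows.

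Order the rows greedily. Given the set $B_{k-1}$ of the first $k-1$ rows, put in position $k$ a remaining row $\ell$ that maximizes $\vol(\ell,B_{k-1})$, and let $w_k$ be this maximum. If $\ell'$ is the row in position $k+1$, then
\[ w_{k+1}=\vol(\ell',B_k)\le\vol(\ell',B_{k-1})\le w_k.\]
Set $w_{L+1}=0$. For $k\ge1$, the slots of $\Pi_k$ have total size at most $1-w_k+w_{k+1}\le1$. The slots of $\Pi_0$ have total size $w_1\le1$.
\end{proof}

\subsection{The Algorithm}

\begin{theorem}\label{thm:one}
There is a polynomial-time algorithm for GAP with profit at least $0.646\,\OPTLP$.
\end{theorem}

\begin{proof}
We first obtain expected profit at least $0.6469\,\LP$, and then derandomize. The theorem follows by taking $\eps=10^{-3}$ in Fact~\ref{fact:lp}.

\paragraph{Algorithm.}
\begin{enumerate}
\item Compute a solution by {\bf independent rounding}.
\item Independently for each bin $i$, choose a {\bf random plan} as follows. Draw $L=20$ sets independently according to $(x_{i,S})_S$, and apply Lemma~\ref{lem:split}, breaking ties in size by a fixed order. Choose each of $\Pi_0,\ldots,\Pi_{20}$ with probability $3/65$. With the remaining probability $2/65$, choose the plan consisting of one rigid slot for the largest sampled item. (If all sampled sets are empty, the plan is empty.)
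\item Compute a {\bf maximum-weight matching} between the slots of the chosen plans and the items. A slot of bin $i$ is joined to each item $j$ it contains by an edge of weight $p_{ij}$. Place each matched item in the bin of its slot.
\item Return the better of the two solutions.
\end{enumerate}

\paragraph{Intuition.}
Line~1 is tight only for items spread thinly over many bins. Such an item is requested a Poisson number of times with mean~1. In line~2, it instead receives a Poisson number of half-requests with mean $24/13$, and fewer requests are wasted. Items that are concentrated on a few bins gain little from splitting, but they already do well in line~1.

\paragraph{Analysis of the matching (line 3).}
Let $z_{ij}\in\{0,\frac12,1\}$ be the supply of $j$ in the plan of bin $i$. For a point $(j,t)$, let $Z=\sum_{i:\,p_{ij}\ge t}z_{ij}$. Let each item collect its supply from the bins in decreasing order of profit, stopping when it has one unit. Since a slot supplies at most one unit in total, this is a fractional matching, and its weight is $\int\min\{1,Z\}$. The bipartite matching polytope is integral, so line~3 earns at least this much.

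\paragraph{Analysis of one plan (line 2).}
Fix a bin $i$ and an item $j$ with $y=y_{ij}>0$. Define
\[ q=\Pr[z_{ij}=0],\qquad u=\tfrac12\Pr[z_{ij}=\tfrac12],\qquad h(y)=\max\{1.156-y/2,\ 1.081\}.\]
The item lies in $20y$ of the sampled sets in expectation, and in at least one of them with probability $\rho=1-(1-y)^{20}$. Let $\tau\in[0,\rho]$ be the probability that it is the largest sampled item. By Lemma~\ref{lem:split},
\[ \Pr[z_{ij}=\tfrac12]=\frac{3(2\rho-\tau)}{65}\qquad\text{and}\qquad\Pr[z_{ij}=1]=\frac{3(20y-\rho)+2\tau}{65}.\]
Therefore
\begin{equation}\label{eq:qu}
q=1-\frac{60y+3\rho-\tau}{65}\ \ge\ \frac2{65}\qquad\text{and}\qquad u=\frac{3\rho-3\tau/2}{65}.
\end{equation}
Lemma~\ref{lem:calc} below, an elementary calculation, shows that
\begin{equation}\label{eq:calc}
-\ln q\ \ge\ \frac{2u}q\qquad\text{and}\qquad-\ln q-\frac{2u}{3q}\ \ge\ y\,h(y).
\end{equation}

\paragraph{Combining the two solutions (line 4).}
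Fix a point $(j,t)$ with $Y>0$. Below, $i$ ranges over the bins with $y_i>0$, and $q_i,u_i$ are the above quantities for bin $i$ and item $j$. Let
\[ \bar y=\frac1Y\sum_iy_i^2,\qquad H=\frac1Y\sum_i(-\ln q_i),\qquad X=\frac1Y\sum_i\frac{u_i}{q_i}.\]
By (\ref{eq:calc}) and the convexity of $h$, we have $H\ge2X$ and $H-2X/3\ge h(\bar y)$. The plans are independent, so
\begin{align*}
\Ex[\min\{1,Z\}]&=\ 1-\Pr[Z=0]-\tfrac12\Pr[Z=\tfrac12]\\
&=\ 1-\Big(\prod_iq_i\Big)\Big(1+\sum_i\frac{u_i}{q_i}\Big)\ =\ f(Y),
\end{align*}
where $f(\lambda)=1-e^{-\lambda H}(1+\lambda X)$. We have $f(0)=0$ and $f''(\lambda)=-He^{-\lambda H}(H-2X+\lambda HX)\le0$ for $\lambda\ge0$. Hence $f(Y)\ge Yf(1)$. Since $1+X=\frac32\big(1+\frac{2X-1}3\big)\le\frac32e^{(2X-1)/3}$, it follows that
\[ \Ex[\min\{1,Z\}]\ \ge\ Y\Big(1-\tfrac32e^{-1/3-h(\bar y)}\Big).\]
By (\ref{eq:Q}), line~1 covers the point with probability at least $1-e^{-Y(1+\bar y/2)}\ge Y(1-e^{-1-\bar y/2})$. The average of the two bounds is $Y(1-F(\bar y))$, where
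\[ F(\bar y)=\tfrac12e^{-1-\bar y/2}+\tfrac34e^{-1/3-h(\bar y)}.\]
The function $h$ is affine on $[0,0.15]$ and constant on $[0.15,1]$. So $F$ is convex on the first interval and decreasing on the second. Its maximum is therefore the larger of $F(0)=0.35308\ldots$ and $F(0.15)=0.35296\ldots$, which is less than $0.3531$. Integrating over all points shows that the two solutions have average expected profit at least $0.6469\,\LP$.

\paragraph{Derandomization.}
In both lines 1 and 2, the bins make independent choices from explicit distributions of polynomial support. For each item, only polynomially many thresholds $t$ matter. So the expected measure of the covered points, and the expectation of $\int\min\{1,Z\}$, can be computed exactly after any of these choices have been fixed. The method of conditional expectations now applies to each line.
\end{proof}

\begin{lemma}\label{lem:calc}
Let $y\in(0,1]$, $\rho=1-(1-y)^{20}$, and $\tau\in[0,\rho]$. Then the numbers $q,u$ in (\ref{eq:qu}) satisfy (\ref{eq:calc}).
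\end{lemma}

\begin{proof}
For $\gamma\ge2/3$, the derivative of $-\ln q-\gamma u/q$ with respect to $\tau$ is
\[ \frac1{65}\left(\frac{3\gamma/2-1}q+\frac{\gamma u}{q^2}\right)\ \ge\ 0.\]
So we may assume $\tau=0$. Let $\mu=12y/13$ and $v=1-q=\mu+u$. Since $\rho\le\min\{20y,1\}$, we have $u\le\min\{\mu,3/65\}$. Define
\[ g(y)=\Big(1+\frac{6y}{13}\Big)\Big(\frac{12}{13}+\frac{\rho}{65y}\Big),\qquad\text{so that}\qquad y\,g(y)=\Big(1+\frac\mu2\Big)\Big(\mu+\frac u3\Big).\]
We first prove (\ref{eq:calc}) with $g$ in place of $h$, and then show that $g\ge h$.

\paragraph{The case $y\le0.9$.}
We claim that $v(1-v)\ge2u$. If $0.1\le y\le0.9$, then $0.13\le v\le0.88$, and so $v(1-v)>0.1>6/65$. If $y\le0.1$, the Bonferroni inequality gives $20y-\rho\ge190y^2-1140y^3\ge76y^2$. Hence
\[ v-2u\ =\ \mu-u\ \ge\ \tfrac{228}{65}\,y^2\ \ge\ 4\mu^2\ \ge\ v^2,\]
which proves the claim.

It follows that $2u/q\le v\le-\ln q$. Also, $u/q=u+uv+v^2u/q\le u+uv+v^3/2$. Using $-\ln q\ge v+v^2/2+v^3/3$ and $u\le\mu$, we get
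\[ -\ln q-\frac{2u}{3q}\ \ge\ \mu+\frac u3+\frac{(\mu+u)(3\mu-u)}6\ \ge\ \mu+\frac u3+\frac{\mu^2}2+\frac{\mu u}6\ =\ y\,g(y).\]

\paragraph{The case $y>0.9$.}
Here $2/65\le q\le1/8$. The function $-q\ln q$ is increasing on this range, so $-q\ln q\ge\frac2{65}\ln\frac{65}2>\frac6{65}\ge2u$. This is the first inequality, and it implies the second:
\[ -\ln q-\frac{2u}{3q}\ \ge\ -\frac23\ln q\ \ge\ \frac23\ln8\ >\ 1.38\ >\ \frac{19}{13}\cdot\frac{61}{65}\ \ge\ y\,g(y).\]

\paragraph{Comparing $g$ and $h$.}
Since $\rho/y=\sum_{k=0}^{19}(1-y)^k$, we can write
\[ g(y)=\frac{12}{13}+\frac{72y}{169}+\frac1{65}\left(\sum_{k=0}^{19}(1-y)^k+\frac6{13}-\frac6{13}(1-y)^{20}\right).\]
This function is convex on $[0,1]$. Indeed, the term $k=19$ has second derivative $342(1-y)^{17}$, which is at least $\frac6{13}\cdot380(1-y)^{18}$, and the other terms of the sum are convex. Direct evaluation gives $g(0.1)>1.1070$ and $-0.491<g'(0.1)<-0.490$. The tangent at $0.1$ thus shows that $g(y)\ge1.156-y/2$ for all $y\in(0,1]$. This proves $g\ge h$ for $y\le0.15$. For $y\ge0.15$ we have $\rho\ge0.96$, and the AM--GM inequality gives
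\[ g(y)\ \ge\ \frac{12}{13}+\frac{72y}{169}+\frac{0.96}{65y}\ \ge\ \frac{12}{13}+2\sqrt{\frac{72\cdot0.96}{169\cdot65}}\ >\ 1.081.\qedhere\]
\end{proof}

\section{Hardness in High Dimension}\label{sec:hard}

Finally, we show that some dependence on $d$ in Theorem~\ref{thm:all} is necessary.

\begin{theorem}\label{thm:hard}
For every $\eps>0$, there is a constant $d$ such that $d$-GAP is NP-hard to approximate within factor $1-1/e+\eps$, even with identical bins and unit profits.
\end{theorem}

We color a bounded-degree set system and spend a few coordinates on each combination of colors. Bhore, Chan, and Manurangsi~\cite[Section~6.2]{BCM} use such a coloring to realize set systems by boxes, and Sandeep~\cite{Sandeep} earlier represented bounded set systems by packing constraints in his work on vector bin packing. The argument is a routine variant of theirs. We start from Feige's theorem, in the bounded form recorded in~\cite{BCM}.

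\begin{fact}[\cite{Feige}]\label{fact:feige}
For every $\eps>0$, there are constants $c$ and $f$ such that maximum coverage is NP-hard to approximate within factor $1-1/e+\eps$ on instances where sets have size at most $c$ and elements lie in at most $f$ sets.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Take such an instance, in which $k$ sets are to be chosen and, without loss of generality, every element lies in some set. Create $k$ identical bins and an item of profit~1 for each element. It suffices to choose sizes so that a set of items fits exactly when it is contained in an input set.

Join two elements by an edge if they lie in a common set. This graph has degree less than $cf$. Color it greedily with $C=(cf)^2+1$ colors so that elements at distance at most~2 have different colors. Each element then has at most one neighbor of each color, and none of its own color.

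For each pair of colors $\alpha<\beta$, the edges between these two colors form a matching. Give the elements $a$ of these colors numbers $\theta_a\in(0,\frac12)$, such that two distinct elements have equal numbers iff they are matched. Add two coordinates, in which $a$ has size $(\frac12+\theta_a,\frac12-\theta_a)$ if it has color $\alpha$, size $(\frac12-\theta_a,\frac12+\theta_a)$ if it has color $\beta$, and size $(0,0)$ otherwise. These constraints forbid precisely the non-adjacent pairs of elements with colors in $\{\alpha,\beta\}$. So a set satisfies all of them iff it is a clique.

Next, consider any set $D$ of at least two colors. A clique whose color set is exactly $D$ is determined by any one of its members. Call such a clique \emph{bad} if no input set contains it. Add one coordinate, in which the members of these bad cliques have size $1/(|D|-1)$ and all other items have size~0. A clique violates this constraint iff it has $|D|$ items of nonzero size, that is, iff it contains a bad clique with color set $D$.

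Thus a set fits iff it is a clique with no bad subclique, which holds iff it is contained in an input set. The dimension is at most $C^2+2^C$.
\end{proof}

{\small
\begin{thebibliography}{FGMS11}

\bibitem[BCM26]{BCM} S.~Bhore, T.~M. Chan, and P.~Manurangsi. Approximation algorithms for geometric maximum coverage. arXiv:2607.29160, 2026.

\bibitem[CG10]{CG} D.~Chakrabarty and G.~Goel. On the approximability of budgeted allocations and improved lower bounds for submodular welfare maximization and GAP. \emph{SIAM J. Comput.}, 39(6), 2010.

\bibitem[CH12]{CH} T.~M. Chan and S.~Har-Peled. Approximation algorithms for maximum independent set of pseudo-disks. \emph{Discrete Comput. Geom.}, 48(2), 2012.

\bibitem[CK05]{CK} C.~Chekuri and S.~Khanna. A polynomial time approximation scheme for the multiple knapsack problem. \emph{SIAM J. Comput.}, 35(3), 2005.

\bibitem[CKS23]{CKS} T.~Cohen, A.~Kulik, and H.~Shachnai. Improved approximation for two-dimensional vector multiple knapsack. In \emph{Proc. ISAAC}, 2023.

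\bibitem[FC84]{FC} A.~M. Frieze and M.~R.~B. Clarke. Approximation algorithms for the $m$-dimensional 0--1 knapsack problem: worst-case and probabilistic analyses. \emph{European J. Oper. Res.}, 15(1), 1984.

\bibitem[Fei98]{Feige} U.~Feige. A threshold of $\ln n$ for approximating set cover. \emph{J. ACM}, 45(4), 1998.

\bibitem[FGMS11]{FGMS} L.~Fleischer, M.~X. Goemans, V.~S. Mirrokni, and M.~Sviridenko. Tight approximation algorithms for maximum separable assignment problems. \emph{Math. Oper. Res.}, 36(3), 2011. Preliminary version in \emph{Proc. SODA}, 2006.

\bibitem[FL81]{FL} W.~Fernandez de la Vega and G.~S. Lueker. Bin packing can be solved within $1+\eps$ in linear time. \emph{Combinatorica}, 1(4), 1981.

\bibitem[FV06]{FV} U.~Feige and J.~Vondr\'ak. Approximation algorithms for allocation problems: improving the factor of $1-1/e$. In \emph{Proc. FOCS}, 2006.

\bibitem[LRS11]{LRS} L.~C. Lau, R.~Ravi, and M.~Singh. \emph{Iterative Methods in Combinatorial Optimization}. Cambridge University Press, 2011.

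\bibitem[San21]{Sandeep} S.~Sandeep. Almost optimal inapproximability of multidimensional packing problems. In \emph{Proc. FOCS}, 2021.

\bibitem[ST93]{ST} D.~B. Shmoys and \'E.~Tardos. An approximation algorithm for the generalized assignment problem. \emph{Math. Program.}, 62, 1993.

\end{thebibliography}
}

\end{document}
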